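\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\oK}{\overline K}
\newcommand{\wC}{\widetilde C}

\title{Dense analytic curves on non-Archimedean K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every K3 surface over a complete, algebraically closed,
non-Archimedean field of characteristic zero receives an analytic map from
$\Gm$ with Zariski dense image. There is no condition on the Picard number,
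the reduction type or the residue characteristic. This proves the
non-Archimedean form of Campana's conjecture, due to Morrow and Rosso, for all
surfaces of Kodaira dimension zero. The maps are obtained by splicing the Tate
uniformizations of two families of genus one curves whose limits share a
rational component.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a field of characteristic zero, complete with respect to a
nontrivial non-Archimedean absolute value, and let $X$ be an algebraic K3
surface over $K$. By a \emph{cylinder} in $X$ we mean a rigid analytic map
$\Gm\to X$. After a finite extension of $K$, nonconstant cylinders are easy to
find: one can parameterize a rational curve, or uniformize a Tate curve mapping
to $X$. Each of these has an algebraic curve as its Zariski closure.

The question is whether some cylinder is Zariski dense. Over $\mathbb C$, the
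corresponding question about entire curves is a case of Campana's conjecture
\cite{Ca} that a projective manifold is special exactly when it contains a
Zariski dense entire curve. Varieties of Kodaira dimension zero are special.

Morrow and Rosso \cite{MR} formulated the non-Archimedean conjecture. For $K$
algebraically closed, they call a variety $Y$ \emph{$K$-analytically special}
if there is an analytic map $U\to Y$ with Zariski dense image, where $U$ is a
dense open subset, with complement of codimension at least two, of the
analytification of a connected algebraic group. They conjecture that a smooth
projective variety is special if and only if it is $K$-analytically special.

An abelian surface has this property because it is a group, and a Kummer
surface inherits it. A general K3 surface is not dominated by an algebraic
group, so a transcendental map is needed. Such maps can be scarce. For
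instance, every cylinder in an abelian variety with good reduction is constant
\cite{Ch}. We show that for K3 surfaces the reduction plays no role.

The construction starts from a \emph{circuit} (Def.~\ref{def:circuit}). This
is a closed loop of rational curves on $X$, each with two marked points on its
normalization, which passes to a different branch at every junction. The curves
may be arbitrarily singular, and the branches may be tangent. Write $\nu$ for
the normalization map of a curve and $D$ for a closed disc centered at $0$. We
prove the following two statements.

\begin{maintheorem}\label{thm:one}
Suppose that a marked rational curve $(C,P,P')$ on $X_{\oK}$ belongs to two
circuits with different supports. Then, after a finite extension of $K$, there
is an analytic map $F\colon\Gm\times D\to X$ such that
\begin{enumerate}
\item $F(\,\cdot\,,0)$ is the map
$\nu\colon\wC\setminus\{P,P'\}\cong\Gm\to X$,
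\item $F(\,\cdot\,,t)$ has Zariski dense image for every
$t\in D(\oK)\setminus\{0\}$,
\item $F$ is generically \'etale.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:two}
All but finitely many rational curves on $X_{\oK}$ have a marking which belongs
to two circuits with different supports.
\end{maintheorem}

So although a rational curve on $X$ is rigid, it almost always moves once two
suitable points are removed. There are infinitely many rational curves on
$X_{\oK}$ by \cite{CGL}, and we obtain:

\begin{maincorollary}\label{cor:three}
Every K3 surface over $K$ contains a Zariski dense cylinder, defined over a
finite extension of $K$. If $K$ is algebraically closed, then every smooth
projective surface of Kodaira dimension zero is $K$-analytically special. So is
every smooth projective variety rationally dominated by a product of K3
surfaces and abelian varieties, such as a Hilbert scheme of points on a K3
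surface.
\end{maincorollary}

Here is the plan for Theorem~\ref{thm:one}. A circuit is a stable map of genus
one. Since rational curves do not move, it deforms to a family of smooth genus
one curves sweeping out $X$ (Prop.~\ref{prop:smoothing}). Uniformizing this
family gives a map $\phi\colon\Gm\times D\to X$, which we call a \emph{Tate
chart}. The $2$-form of $X$ determines the leading term of $\phi$ along $C$,
independently of the rest of the circuit (Lem.~\ref{lem:leading}). It follows
that the charts of two circuits differ, over a circle in $\Gm$, by an
automorphism close to the identity (Prop.~\ref{prop:transition}). We factor
this automorphism into a part extending inside the circle and a part extending
outside (Lem.~\ref{lem:factor}). This splices the inner half of one chart to
the outer half of the other. Each resulting cylinder accumulates on one
algebraic curve at $0$ and on a different one at $\infty$, so it is Zariski
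dense.

Theorem~\ref{thm:two} follows by restricting to rational curves a nonconstant
unit on the complement of a sufficiently large union of rational curves.

\subsection*{Relation to earlier work}

Over $\mathbb C$, Buzzard and Lu \cite{BL} proved that elliptic and Kummer K3
surfaces are dominated by $\mathbb C^2$. Xie and Zhao \cite{XZ} showed that Oka
K3 surfaces have dense periods, and the preprint \cite{OAI} proves that every
complex K3 surface is Oka. These results have no direct non-Archimedean
translation, since an elliptic curve over $K$ receives no nonconstant analytic
map from $\mathbb A^1$.

The non-Archimedean theory has mostly concerned the degeneracy of analytic
maps, see Cherry \cite{Ch} and Javanpeykar--Vezzani \cite{JV}. As in
\cite{JV}, our source is $\Gm$, and we make no claim about maps from
$\mathbb A^1$. To our knowledge, the conjecture of \cite{MR} was not previously
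known for any K3 surface of geometric Picard number one.

The algebraic input consists of the theorems of Bogomolov--Mumford \cite{MM}
and Chen--Gounelas--Liedtke \cite{CGL}. Smoothing a rigid union of rational
curves by a dimension count for stable maps is a known technique, used in
\cite{BHT} in genus zero and in \cite{CGL,CG} in genus one.
Proposition~\ref{prop:smoothing} is a version of it. Lemma~\ref{lem:factor} is
a nonlinear form of Cartan's lemma. Geometrically, it is a rigid analytic case
of Kodaira's theorem \cite{Ko}, by which a rational curve with trivial normal
bundle moves. The new step is the comparison and splicing of two Tate charts.

\subsection*{Summary of contents}

Section~\ref{sec:curves} recalls results on curves on K3 surfaces, defines
circuits and smooths them. Section~\ref{sec:annuli} contains the factorization
lemma. In Section~\ref{sec:charts} we construct Tate charts and compare them.
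Theorem~\ref{thm:one} is proved in Section~\ref{sec:main}, and
Theorem~\ref{thm:two} and Corollary~\ref{cor:three} in
Section~\ref{sec:existence}.

\section{Curves on K3 surfaces}\label{sec:curves}

In this section $X$ is a K3 surface over an algebraically closed field of
characteristic zero, with a fixed ample class $H$.

\subsection{Rational curves and stable maps}

A \emph{rational curve} is an integral curve $C\subset X$ whose normalization
$\wC$ is $\mathbb P^1$. We use four known facts. Those stated in the literature
over $\mathbb C$ extend to our setting by the Lefschetz principle.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item There are finitely many rational curves of each $H$-degree on $X$.
\item There is an effective ample divisor on $X$ whose components are all
rational curves.
\item There are infinitely many rational curves on $X$.
\item For $\beta\ne0$, the Deligne--Mumford stack
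$\overline{\mathcal M}_g(X,\beta)$ of stable maps has dimension at least $g$
at each of its points.
\end{enumerate}
\end{theorem}

Part (1) holds because $X$ is not uniruled. Part (2) is the theorem of Bogomolov
and Mumford, see \cite{MM} and \cite[Ch.~13]{Hu}. Part (3) is
\cite[Thm.~A]{CGL}. Part (4) follows from the reduced obstruction theory, which
has virtual dimension $g$, see \cite{MP,KT}.

\subsection{Circuits}

\begin{definition}\label{def:circuit}
A \emph{marked rational curve} is a triple $(C,P,P')$ in which $C$ is a
rational curve and $P\ne P'$ are points of $\wC$. A \emph{circuit} is a
sequence of marked rational curves $(C_j,P_j,P_j')$, indexed by
$j\in\mathbb Z/n$ with $n\ge1$, such that for all $j$
\begin{equation}\label{eq:circuit}
\nu(P_j')=\nu(P_{j+1})\qquad\text{and}\qquad
(C_j,P_j')\ne(C_{j+1},P_{j+1}).
\end{equation}
Its \emph{support} is $\bigcup_jC_j$. A curve may occur more than once.
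\end{definition}

Gluing $P_j'\in\wC_j$ to $P_{j+1}\in\wC_{j+1}$ produces a polygon $T$ of $n$
projective lines and a stable map $g\colon T\to X$ of genus one.

\begin{example}
Let $C$ be a rational curve with a node, and let $P,P'$ be the preimages of the
node. Then $(C,P,P')$ alone is a circuit. If another rational curve $C^*$
meets $C$ at two points $Q,Q'$ which are smooth on both curves, then
\[
(C,P,P'),\quad(C,P,Q),\quad(C^*,Q,Q'),\quad(C,Q',P')
\]
is a circuit with a different support.
\end{example}

\subsection{Smoothings}

\begin{proposition}\label{prop:smoothing}
Let $g\colon T\to X$ be the stable map of a circuit. There is a family of
stable maps $\pi\colon\cE\to B$, $G\colon\cE\to X$ over a smooth pointed curve
$(B,0)$ such that the central fiber is $g$, the other fibers $\cE_b$ are
smooth, and $G$ is dominant.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:known}(4), there is a family with central fiber $g$ over a
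smooth connected curve $B$ whose classifying map is quasi-finite. We shrink $B$
and make \'etale base changes as needed.

Suppose that $G$ is not dominant. Every irreducible component of $\cE$ contains
a component of $T$, so it maps onto one of the curves $C_j$.

We claim that no node of $T$ is smoothed. At a smoothed node, $\cE$ has a local
equation $xy=b^m$ and is normal. A neighborhood of the node then maps
dominantly to a single curve $C$, and this map lifts to $\wC$. The two adjacent
members of the circuit have $C_j=C_{j+1}=C$. Since $\nu$ is birational, the
lift induces the identity on $\wC_j$ and on $\wC_{j+1}$ near the node. Hence
$P_j'=P_{j+1}$, contrary to \eqref{eq:circuit}.

So $\cE$ is obtained by gluing $\mathbb P^1$-bundles $\cE_j\to B$ along
sections. The map $\cE_j\to\wC_j\times B$ is an isomorphism over $0$, hence
near $0$. The gluing sections define maps
\[
B\to\wC_j\times_X\wC_{j+1},\qquad 0\mapsto(P_j',P_{j+1}).
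\]
The target is finite if $C_j\ne C_{j+1}$. Otherwise it is the union of the
diagonal and a finite set. In both cases $(P_j',P_{j+1})$ is an isolated point,
by \eqref{eq:circuit}. These maps are therefore constant, and so is the family.
This contradicts quasi-finiteness.

Thus $G$ is dominant. If the general fiber of $\pi$ were singular, it would be
a polygon of rational curves of bounded degree, contradicting
Theorem~\ref{thm:known}(1).
\end{proof}

\section{Automorphisms of annuli}\label{sec:annuli}

We return to the valued field $K$. Varieties are identified with their rigid
analytifications, for which a general reference is \cite{FP}.

\subsection{Small maps}

Let $A=\{|z|=1\}$ and $D=\{|t|\le\delta\}$, where $\delta\in|K^*|$. The ring
$R=\cO(A\times D)$ is the Banach algebra of series
\[
f=\sum_{m\in\mathbb Z,\ n\ge0}a_{mn}z^mt^n,\qquad
|a_{mn}|\delta^n\to0,\qquad \|f\|=\max|a_{mn}|\delta^n .
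\]
Write $R=R_+\oplus R_-$, where $R_+$ consists of the series with only $m\ge0$
and $R_-$ of those with only $m<0$. The projections $\pi_\pm$ preserve $tR$ and
do not increase norms. Elements of $R_+$ converge for $|z|\le1$, and elements
of $R_-$ converge for $1\le|z|\le\infty$. The norm of a fixed element of $tR$
tends to $0$ as $D$ shrinks.

\begin{definition}
For $\xi=(\alpha,\beta)\in(tR)^2$ with
$\|\xi\|=\max(\|\alpha\|,\|\beta\|)<1$, define
\[
\psi_\xi\colon A\times D\to A\times D,\qquad
\psi_\xi(z,t)=\bigl(z(1+\alpha),\,t(1+\beta)\bigr).
\]
We call such maps \emph{small}. A small map is \emph{inner} if
$\xi\in R_+^2$ and \emph{outer} if $\xi\in R_-^2$.
\end{definition}

A small map is the identity on $A\times\{0\}$. The same formula extends an
inner map to a self-map of $\{0<|z|\le1\}\times D$, and an outer map to a
self-map of $\{1\le|z|<\infty\}\times D$.

\subsection{Factorization}

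\begin{lemma}\label{lem:factor}
The small maps form a group under composition. For each small map $\psi$, there
are an inner map $\psi_+$ and an outer map $\psi_-$ with
$\psi\circ\psi_+=\psi_-$.
\end{lemma}

\begin{proof}
For $\epsilon<1$, the set $\{r\in R:\|r-1\|\le\epsilon\}$ is a multiplicative
group. So for pairs $\xi'=(\alpha',\beta')$ and $\xi''=(\alpha'',\beta'')$ of
norm less than $1$, and for all integers $m,n$,
\[
\bigl\|(1+\alpha')^m(1+\beta')^n-(1+\alpha'')^m(1+\beta'')^n\bigr\|
\le\|\xi'-\xi''\|.
\]
Applying this to each monomial of $f\in R$ gives
\begin{equation}\label{eq:lip}
\|\psi_{\xi'}^*f\|\le\|f\|,\qquad
\|\psi_{\xi'}^*f-\psi_{\xi''}^*f\|\le\|f\|\,\|\xi'-\xi''\|.
\end{equation}

Let $\psi=\psi_\xi$ with $\xi=(\alpha,\beta)$, and put $\eta=\|\xi\|<1$. Direct
substitution shows that $\psi\circ\psi_{\xi'}=\psi_{\xi'+N(\xi')}$, where
\[
N(\xi')=\bigl((1+\alpha')\,\psi_{\xi'}^*\alpha,\
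(1+\beta')\,\psi_{\xi'}^*\beta\bigr)\in(tR)^2 .
\]
By \eqref{eq:lip}, we have $\|N(\xi')\|\le\eta$ and
$\|N(\xi')-N(\xi'')\|\le\eta\|\xi'-\xi''\|$. In particular, small maps are
closed under composition.

The map $-N$ is a contraction of the closed ball of radius $\eta$ in $(tR)^2$.
Its fixed point gives a right inverse of $\psi$. Since every small map has a
small right inverse, they form a group.

Likewise, $-\pi_+N$ is a contraction of the closed ball of radius $\eta$ in
$(tR_+)^2$. If $\xi_+$ is its fixed point, then
$\xi_++N(\xi_+)=\pi_-N(\xi_+)$ lies in $R_-^2$. Take $\psi_+=\psi_{\xi_+}$.
\end{proof}

\section{Tate charts}\label{sec:charts}

From now on we replace $K$ by finite extensions without comment. Let $\sigma$
be a generator of $H^0(X,\Omega_X^2)$. Fix a marked rational curve $(C,P,P')$
and a coordinate $z$ on $\wC$ with $z(P)=0$ and $z(P')=\infty$.

\subsection{The chart of a circuit}

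\begin{definition}\label{def:chart}
A \emph{Tate chart} along $(C,P,P')$ is an analytic map
$\phi\colon\Gm\times D\to X$ with the following properties.
\begin{enumerate}
\item $\phi(z,0)=\nu(z)$.
\item There is a function $q\in\cO(D)$ such that, for $t\ne0$, we have
$0<|q(t)|<1$ and $\phi(q(t)z,t)=\phi(z,t)$.
\item $\phi^*\sigma$ is not identically zero.
\end{enumerate}
\end{definition}

These properties are preserved by shrinking $D$ and by rescaling the coordinate
$z$. They are also preserved by a substitution $t\mapsto\gamma t^e$ with
$\gamma\in K^*$ and $e\ge1$, which we call a \emph{base change}.

\begin{proposition}\label{prop:chart}
Let $g\colon T\to X$ be a circuit containing $(C,P,P')$. There are a Tate chart
$\phi$ along $(C,P,P')$ and an analytic map $\Lambda$ from $D$ to the linear
system $|g_*T|$ such that $\Lambda(0)=g_*T$ and, for $t\ne0$, the image
$E(t)=\phi(\Gm\times\{t\})$ is an irreducible algebraic curve equal to the
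support of $\Lambda(t)$.
\end{proposition}

\begin{proof}
Take the family of Proposition~\ref{prop:smoothing}, and let $T^0\subset T$ be
the component corresponding to $(C,P,P')$. Let $\cE^\circ\subset\cE$ be the
complement of the nodes of $T$ and of the components of $T$ other than $T^0$.
After an \'etale base change, $\cE^\circ\to B$ has a section. Contracting the
components which miss this section \cite[IV.1]{DR} gives, near $0\in B$, a
Weierstrass model
\[
y^2=x^3+a_4x+a_6
\]
with a nodal central fiber and with relative smooth locus $\cE^\circ$. In
particular, $a_4(0)$ and $a_6(0)$ are nonzero.

Identify a small neighborhood of $0\in B$ with a disc $D$. The function $1/j$
has an isolated zero at $0$. Inverting the series $1/j=q-744q^2+\cdots$ gives a
function $q\in\cO(D)$ with $q(0)=0$ and $0<|q(t)|<1$ for $t\ne0$. Write the
Tate curve with this parameter as $y^2=x^3+b_4x+b_6$, and shrink $D$ so that
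$a_4,a_6,b_4,b_6$ are units. Equality of the $j$-invariants shows that
$\mu=a_6b_4/(a_4b_6)$ satisfies $a_4=\mu^2b_4$ and $a_6=\mu^3b_6$. On a smaller
disc $\mu$ has a square root, so the two models are isomorphic over $D$.

Tate's series \cite{Ta} converge for all $|q|<1$, including $q=0$. They define
an \'etale map $\Gm\times D\to\cE^\circ$ over $D$. For $t\ne0$ it is the
quotient map $\Gm\to\Gm/q(t)^{\mathbb Z}=\cE_t$. For $t=0$ it is an algebraic
isomorphism onto $\wC\setminus\{P,P'\}$. After a substitution
$z\mapsto cz^{\pm1}$, this isomorphism is the one given by our coordinate. Let
$\phi$ be the composition with $G$. Properties (1) and (2) are clear. Property
(3) holds because $G$ is dominant and $K$ has characteristic zero.

Finally, $(G,\pi)_*[\cE]$ is an effective divisor on $X\times B$ which contains
no fiber. Its restriction to $X\times\{t\}$ is $G_*[\cE_t]$, and this defines
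$\Lambda$.
\end{proof}

\begin{lemma}\label{lem:distinct}
Let $\phi_1,\phi_2$ be the charts of two circuits with different supports.
After shrinking $D$, we have $E_1(t_1)\ne E_2(t_2)$ for all nonzero
$t_1,t_2\in D$.
\end{lemma}

\begin{proof}
Let $d_i=H\cdot\Lambda_i(0)$. If $E_1(t_1)=E_2(t_2)$, then
$d_2\Lambda_1(t_1)=d_1\Lambda_2(t_2)$ as divisors. This equation defines a
closed analytic subset of $D\times D$. The subset does not contain $(0,0)$,
because the supports differ. So it misses a smaller bidisc.
\end{proof}

\subsection{Comparison of charts}

Choose rational functions $x,w$ on $X$, regular at the generic point of $C$,
such that $x|_C=z$ and $w$ vanishes to order one along $C$. Then
\begin{equation}\label{eq:sigma}
\sigma=s\,\frac{dx}{x}\wedge dw,
\end{equation}
where $s$ is a unit at the generic point of $C$. Replacing $w$ by $sw$, we may
assume that $s|_C=1$.

Let $V\subset X$ be an affine open set which meets $C$, on which $x^{\pm1}$,
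$w$ and $s$ are regular, and on which $(x,w)\colon V\to\mathbb A^2$ is \'etale.
The set $\nu^{-1}(V)$ is cofinite in $\wC$, so it contains a circle $|z|=r$
with $r\in|K^*|$. Rescaling $z$ and $x$ by the same constant, we may assume
that $\nu(A)\subset V$.

Let $\phi$ be a Tate chart. The preimage of $X\setminus V$ in $A\times D$ is a
closed analytic subset on which $t$ is invertible. So $|t|$ has a positive
lower bound on it, and after shrinking $D$ we have $\phi(A\times D)\subset V$.

\begin{lemma}\label{lem:leading}
There are an integer $k\ge1$ and a constant $\gamma\in K^*$ such that
\[
x\circ\phi\in z\,(1+tR),\qquad w\circ\phi\in\gamma\,t^k(1+tR).
\]
\end{lemma}

\begin{proof}
The first formula follows from $\phi(z,0)=\nu(z)$. For the second, write
\[
\phi^*\sigma=\Bigl(\sum_{m\in\mathbb Z}h_m(t)z^m\Bigr)\frac{dz}{z}\wedge dt
\qquad\text{on }\Gm\times D.
\]
Over $t\ne0$, the automorphism $(z,t)\mapsto(q(t)z,t)$ preserves both $\phi$
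and $\frac{dz}z\wedge dt$. Hence $h_m(q^m-1)=0$, so $h_m=0$ for $m\ne0$. Thus
\begin{equation}\label{eq:flat}
\phi^*\sigma=h_0(t)\,\frac{dz}{z}\wedge dt,\qquad h_0\ne0 .
\end{equation}

The function $w\circ\phi\in R$ vanishes at $t=0$, and it is nonzero by
\eqref{eq:sigma} and \eqref{eq:flat}. So
$w\circ\phi=c(z)t^k+O(t^{k+1})$ with $k\ge1$ and $0\ne c\in\cO(A)$. We have
\begin{align*}
\phi^*s&=1+O(t),\\
\phi^*(dx/x)&=(1+O(t))\,dz/z+O(1)\,dt,\\
\phi^*dw&=O(t^k)\,dz/z+\bigl(k\,c(z)t^{k-1}+O(t^k)\bigr)\,dt .
\end{align*}
Substituting in \eqref{eq:sigma} and comparing with \eqref{eq:flat} gives
$h_0(t)=k\,c(z)t^{k-1}+O(t^k)$. Since $k\ne0$ in $K$, the function $c$ is
constant.
\end{proof}

\begin{proposition}\label{prop:transition}
Let $\phi_1,\phi_2$ be Tate charts along the same marked rational curve. After
a base change in each, and after shrinking $D$, there is a small map $\psi$
such that $\phi_1=\phi_2\circ\psi$ on $A\times D$.
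\end{proposition}

\begin{proof}
Let $k_i,\gamma_i$ be given by Lemma~\ref{lem:leading}, and put $k=k_1k_2$. In
$\phi_i$, make the base change $t\mapsto\gamma_i^{-1/k_i}t^{k/k_i}$. Then
$w\circ\phi_i=t^k(1+u_i)$ with $u_i\in tR$. The binomial series for
$(1+u)^{1/k}$ has a positive radius of convergence, whatever the residue
characteristic. So on a sufficiently small disc we can write
\[
x\circ\phi_i=z(1+\alpha_i),\qquad
w\circ\phi_i=\bigl(t(1+\beta_i)\bigr)^k,
\]
with $\alpha_i,\beta_i\in tR$ of norm less than $1$. In other words,
$(x,w)\circ\phi_i=\kappa\circ\chi_i$, where $\kappa(z,t)=(z,t^k)$ and $\chi_i$
is small.

By Lemma~\ref{lem:factor}, the map $\psi=\chi_2^{-1}\circ\chi_1$ is small. The
two maps $\phi_1$ and $\phi_2\circ\psi$ from $A\times D$ to $V$ have the same
composition with $(x,w)$. Together they define a map
\[
A\times D\to V\times_{\mathbb A^2}V .
\]
The diagonal is open and closed in the target, because $(x,w)$ is \'etale and
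separated. It contains the image of $A\times\{0\}$. Since $A\times D$ is
connected, the map factors through the diagonal.
\end{proof}

\section{Dense cylinders from circuits}\label{sec:main}

\subsection{Splicing}

Assume the hypothesis of Theorem~\ref{thm:one}. Let $\phi_1,\phi_2$ be the Tate
charts of the two circuits, with periods $q_1,q_2$. Make base changes and
shrink $D$ so that the conclusions of Lemma~\ref{lem:distinct} and
Proposition~\ref{prop:transition} both hold. By Lemma~\ref{lem:factor}, we can
write $\psi\circ\psi_+=\psi_-$ with $\psi_+$ inner and $\psi_-$ outer. Define
\begin{equation}\label{eq:F}
F=\begin{cases}
\phi_1\circ\psi_+&\text{on }\{0<|z|\le1\}\times D,\\
\phi_2\circ\psi_-&\text{on }\{1\le|z|<\infty\}\times D.
\end{cases}
\end{equation}
These two sets form an admissible covering of $\Gm\times D$, and their
intersection is $A\times D$. On it,
$\phi_2\circ\psi_-=\phi_2\circ\psi\circ\psi_+=\phi_1\circ\psi_+$. So $F$ is an
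analytic map $\Gm\times D\to X$.

\begin{lemma}\label{lem:ends}
Let $t\in D(\oK)$ be nonzero, and let $Z\subset X_{\oK}$ be the Zariski closure
of $F(\oK^*\times\{t\})$. There are nonzero $t_1,t_2\in D(\oK)$ such that $Z$
contains $E_1(t_1)$ and $E_2(t_2)$.
\end{lemma}

\begin{proof}
For this $t$, write $\psi_+(z,t)=(z\,u(z),\tau(z))$. The functions $u$ and
$\tau$ are analytic on the whole disc $|z|\le1$, where $|u|=1$ and
$|\tau|=|t|$. Put $t_1=\tau(0)\ne0$.

Fix $\zeta\in\oK^*$ and let $z_n=q_1(t_1)^n\zeta$, so that $z_n\to0$. For large
$n$, the periodicity of $\phi_1$ gives
\[
F(z_n,t)=\phi_1\bigl(z_nu(z_n),\tau(z_n)\bigr)
=\phi_1\bigl(\zeta\,u(z_n)\,r_n^{\,n},\tau(z_n)\bigr),
\qquad r_n=\frac{q_1(t_1)}{q_1(\tau(z_n))}.
\]
We have $r_n\to1$. Once $|r_n-1|<1$, the ultrametric inequality gives
$|r_n^{\,n}-1|\le|r_n-1|$. Therefore
\[
\lim_{n\to\infty}F(z_n,t)=\phi_1\bigl(\zeta\,u(0),t_1\bigr).
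\]
A Zariski closed set is closed in the topology defined by the absolute value,
so this limit lies in $Z$. As $\zeta$ varies, the limit runs over $E_1(t_1)$.

The same argument applies at $z=\infty$, using $\psi_-$ and the sequence
$z_n=q_2(t_2)^{-n}\zeta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:one}}

We check the three properties for the map \eqref{eq:F}. Property (1) holds
because $\psi_\pm$ are the identity at $t=0$. On $A\times D$, the map $F$ is
$\phi_1$ composed with an automorphism. So $F^*\sigma\ne0$, which gives (3).

For (2), let $Z$ be as in Lemma~\ref{lem:ends}. It is irreducible. Indeed, a
proper closed analytic subset of $\Gm$ has finitely many points in each closed
annulus, so $\Gm$ is not the union of two such subsets. By
Lemmas~\ref{lem:distinct} and~\ref{lem:ends}, $Z$ contains two distinct
irreducible curves. Hence $Z=X_{\oK}$. \qed

\section{Existence of circuits}\label{sec:existence}

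\subsection{Proof of Theorem~\ref{thm:two}}

We work over $\oK$. By Theorem~\ref{thm:known}(2) and (3), there is a finite
union $\Sigma$ of rational curves which contains the support of an ample
divisor and has more than $\operatorname{rank}\operatorname{Pic}X$ components.
An ample divisor is connected and meets every curve, so $\Sigma$ is connected.
The components of $\Sigma$ satisfy a nontrivial relation in
$\operatorname{Pic}X$. Hence there is a nonconstant unit $u$ on
$X\setminus\Sigma$.

Call a rational curve $C$ \emph{good} if $C\not\subset\Sigma$ and $u|_C$ is
nonconstant. A curve $C\not\subset\Sigma$ on which $u$ is constant lies in a
member of the pencil defined by $u$, so its degree is bounded. By
Theorem~\ref{thm:known}(1), all but finitely many rational curves are good. If
$C$ is good, then $u$ has a zero $P$ and a pole $P'$ on $\wC$. These are two
distinct points lying over $\Sigma$.

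For points $a,b\in\Sigma$, define a sequence $[a,b]$ of marked rational curves
as follows. Choose points $a=a_0,a_1,\dots,a_r=b$ and components
$C_1,\dots,C_r$ of $\Sigma$ with $a_{j-1},a_j\in C_j$, taking $r\ge0$ as small
as possible. By minimality, the $C_j$ are pairwise distinct and
$a_{j-1}\ne a_j$. Mark $C_j$ by a preimage of $a_{j-1}$ and a preimage of
$a_j$. The sequence $[a,b]$ is empty if $a=b$.

Now let $C$ be good, with the marking $(C,P,P')$ above. Choose another good
curve $C^*\ne C$, with its marking $(C^*,Q,Q')$. Consider the cyclic sequences
\begin{gather*}
(C,P,P'),\ \ [\nu(P'),\nu(P)];\\
(C,P,P'),\ \ [\nu(P'),\nu(Q)],\ \ (C^*,Q,Q'),\ \ [\nu(Q'),\nu(P)].
\end{gather*}
Consecutive members have different underlying curves, except when the first
sequence consists of $(C,P,P')$ alone. In that case \eqref{eq:circuit} holds
because $P\ne P'$. So both sequences are circuits containing $(C,P,P')$. The
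curve $C^*$ lies in the support of the second and not in the support of the
first. \qed

\subsection{Proof of Corollary~\ref{cor:three}}

The first statement follows from Theorems~\ref{thm:one}, \ref{thm:two}
and~\ref{thm:known}(3).

Suppose that $K$ is algebraically closed. Let
$Y=X_1\times\dots\times X_n\times J$ be a product of K3 surfaces and an abelian
variety, and let $\Gamma=\Gm^n\times J$. The product of a dense cylinder in
each $X_i$ with the identity of $J$ is an analytic map $f\colon\Gamma\to Y$
with Zariski dense image.

Let $h\colon Y\dashrightarrow W\subset\mathbb P^N$ be a dominant rational map
to a projective variety, given by sections $s_0,\dots,s_N$ of a line bundle.
By density, the sections $f^*s_i$ are not all zero. Since $\Gamma$ is smooth,
the divisorial part of their common zero locus is Cartier. Removing it from the
linear system gives an analytic map $U\to W$, where $\Gamma\setminus U$ is a
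closed analytic subset of codimension at least two. If the image lay in a
proper closed subset $W'\subset W$, then $f(\Gamma)$ would lie in the union of
the common zero locus of the $s_i$ and the closure of $h^{-1}(W')$. This
contradicts the density of $f(\Gamma)$. So $W$ is $K$-analytically special.

By the Enriques classification, a surface of Kodaira dimension zero is
rationally dominated by a K3 surface or an abelian surface. The Hilbert scheme
$X^{[n]}$ is rationally dominated by $X^n$. \qed

\end{document}
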